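# A Delort theorem for the generalized SQG equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of weak solutions to the generalized surface quasi-geostrophic equations for nonnegative vortex sheets, in the whole range of exponents in which a sheet has finite energy. For the SQG equation itself we obtain global weak solutions for all nonnegative data with finite mass, energy and entropy. This replaces the integrability threshold $L^{4/3}$ by $L\log L$. For the two-dimensional Euler equations we show that nonnegative measure solutions are weakly closed with no energy bound, so that Poupaud's diagonal defect measure does not contribute to the equation. All these results follow from one concentration–cancellation theorem for time-dependent flows. Its proof integrates the momentum form of the equation over hyperplanes and applies a sup-convolution to the resulting convex potential.

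## 1. Introduction

### 1.1. The problem

For $0\le\beta<2$, the generalized SQG equation on $\mathbb R^2$ is

$$\partial_t\theta+\operatorname{div}\big(\theta\,(K^\beta*\theta)\big)=0,\qquad K^\beta(x)=\frac{x^\perp}{|x|^{2+\beta}},\qquad x^\perp=(-x_2,x_1).\tag{1.1}$$

Up to a constant factor, the velocity is $\nabla^\perp(-\Delta)^{-\alpha}\theta$ with $\alpha=1-\beta/2$. The case $\beta=0$ is the Euler equation and $\beta=1$ is SQG.

By a *kernel* we mean an odd continuous map $K:\mathbb R^d\setminus\{0\}\to\mathbb R^d$. For a finite measure $\theta$, set

$$N[K,\theta](\varphi)=\frac12\iint_{x\ne y}K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\,d\theta(x)\,d\theta(y),$$

$$E[K,\theta]=\iint_{x\ne y}|x-y|\,|K(x-y)|\,d|\theta|(x)\,d|\theta|(y).$$

Then $|N[K,\theta](\varphi)|\le\|\nabla^2\varphi\|_\infty E[K,\theta]$. We abbreviate

$$E_\beta(\theta)=E[K^\beta,\theta]=\iint_{x\ne y}|x-y|^{-\beta}\,d|\theta|\,d|\theta|.$$

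Write $\mathcal M_+$ for the finite nonnegative measures. *Narrow* convergence means convergence against bounded continuous functions. If $\beta>0$ and $\mu\in\mathcal M_+$ has no atoms, then $E_\beta(\mu)=c_\beta\|\mu\|_{\dot H^{-\alpha}}^2$. The quantity $E_0(\mu)$ is always finite.

**Definition.** A *global weak solution* of (1.1) is a narrowly continuous curve $\theta(t)$, $t\geq0$, of finite measures with $E_\beta(\theta)\in L^1_{\rm loc}[0,\infty)$ such that

$$\int\varphi\,d\theta(t)-\int\varphi\,d\theta(0)=\int_0^tN[K^\beta,\theta(\tau)](\varphi)\,d\tau\qquad\text{for all }t\ge0,\ \varphi\in C_c^\infty(\mathbb R^2).\tag{1.2}$$

This is the standard symmetrized formulation [D, S1, CIN]. For $\beta>0$ and nonatomic measures it agrees with the commutator formulation [M, DY], which extends the nonlinearity from smooth functions to $\dot H^{-\alpha}$ by continuity. Indeed, let $\rho_\varepsilon$ be a standard even mollifier. Then $|\cdot|^{-\beta}*\rho_\varepsilon*\rho_\varepsilon\le C|\cdot|^{-\beta}$ for $\beta<d$, so dominated convergence gives

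$$N[K,\theta*\rho_\varepsilon](\varphi)\to N[K,\theta](\varphi)\tag{1.3}$$

whenever $|K(x)|\le C|x|^{-1-\beta}$, $\theta$ has no atoms, and $\iint|x-y|^{-\beta}d|\theta|\,d|\theta|<\infty$.

Delort [D] proved that the Euler equation has a global weak solution for nonnegative measure data of locally finite energy. We ask whether this extends to $\beta>0$.

Delort's argument does not extend. For $\beta=0$, the integrand of $N$ is bounded while the kernel of the kinetic energy is logarithmic. The energy therefore makes the part of $N$ near the diagonal small. For $\beta>0$ the two singularities have the same order. Energy can also concentrate: the steady radial bumps $\ell^{\beta/2-2}\rho(x/\ell)$ have constant energy and tend to zero in $L^p$ for every $p<4/(4-\beta)$.

### 1.2. Previous results

For SQG, Resnick [R] constructed global weak solutions for $L^2$ data, and Marchand [M] for $L^p$ data with $p>4/3$. (The theorem in [M] for general $\dot H^{-1/2}$ data concerns the dissipative equation.) De Rosa, Latocca and Park [DLP] reached $L^{4/3}(\mathbb T^2)$. Constantin, Ignatova and Nguyen [CIN] reached the Lorentz space $L^{4/3,2}$, on the plane and on bounded domains.

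For $0<\beta<2$, De Rosa and Yuzbasioglu [DY] treated data in $L^{4/(4-\beta)}(\mathbb T^2)$. For the three-dimensional quasi-geostrophic system, Novack [N] treated interior data in $L^q$, $q>6/5$, and boundary data in $L^p$, $p>4/3$, extending Puel and Vasseur [PV].

To our knowledge these are the best general existence results for $\beta>0$. Each of these spaces embeds in the energy space, at least locally, and each proof excludes concentration of energy.

For $\beta=0$, Schochet [S2] extended Delort's theorem to limits of point vortices with bounded energy. A recent preprint of Li [L] treats signed measures in $H^{-1}$ by convex integration. Without an energy bound, existence is known for $L^1$ data [BBC]. For general nonnegative measures, Poupaud [P] obtained solutions up to a diagonal defect measure.

### 1.3. New results

**Theorem 1 (existence).** *Let $0\le\beta<2$ and $\theta_0=\mu_0-\zeta_0$, where $\mu_0\in\mathcal M_+(\mathbb R^2)$, $E_\beta(\mu_0)<\infty$, and $0\le\zeta_0\in L^1\cap L^\infty$.*

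* *If $\beta<1$, assume nothing more.*
* *If $\beta=1$, assume that $\mu_0$ is a function with $\int\mu_0\log(1+\mu_0)<\infty$.*
* *If $\beta>1$, assume that $\mu_0\in L^\beta$ and $\zeta_0=0$.*

*Then (1.1) has a global weak solution $\theta=\mu-\zeta$ with datum $\theta_0$, where $\mu(t)$ and $\zeta(t)$ satisfy the same hypotheses uniformly in $t$. If $\beta>0$ and $\mu_0$ has no atoms, then $\|\theta(t)\|_{\dot H^{-\alpha}}\le\|\theta_0\|_{\dot H^{-\alpha}}$ for all $t$.*

A sheet of positive continuous strength on a smooth closed curve has finite $E_\beta$ exactly when $\beta<1$. So Theorem 1 covers the whole range in which such sheets have finite energy.

For SQG, the theorem covers the fronts $|x_2|^{-a}\mathbf 1_{[-1,1]^2}$ for all $a<1$. These belong to $L^{4/3,2}$ only for $a<3/4$. For $1<\beta<2$, note that $\beta<4/(4-\beta)$.

The next theorem shows that the natural approximations have weak solutions as limits. Weak solutions of the dissipative equation are defined by adding the linear term to (1.2).

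**Theorem 2 (weak stability).** *Let $0\le\beta<2$, $0<\gamma\le2$ and $0\le\varepsilon_n\to0$. Let $\theta_n\ge0$ be global weak solutions of*

$$\partial_t\theta_n+\operatorname{div}\big(\theta_n(K^\beta*\theta_n)\big)+\varepsilon_n(-\Delta)^{\gamma/2}\theta_n=0.$$

*Suppose that the mass of $\theta_n(t)$ and $E_\beta(\theta_n(t))$ are bounded uniformly in $n$ and $t$, and that $\theta_n(0)\to\mu_0$ narrowly. If $\beta\ge1$, suppose also that $\mu_0$ is as in Theorem 1 and that the $\theta_n(t)$ are functions with*

$$\int(\theta_n(t)-h)_+\,dx\le\int(\mu_0-h)_+\,dx\qquad\text{for all }h,t\ge0.\tag{1.4}$$

*Then a subsequence converges narrowly at every time, and every such limit is a global weak solution of (1.1) with datum $\mu_0$.*

Condition (1.4) is the usual maximum principle for viscous solutions with mollified data. Theorem 2 has two further consequences.

* For $\beta=0$, the inviscid limits of Navier–Stokes solutions with any initial vorticity in $\mathcal M_+$ satisfy (1.2) with no defect term. Atoms and infinite energy are allowed.
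* Systems of positive point vortices are weak solutions with constant $E_\beta$. For $\beta<1$, their mean-field limits with bounded $E_\beta$ are therefore weak solutions. In contrast with the modulated energy method [Se], the limit need not be regular. The convergence is only along subsequences.

Finally, consider the quasi-geostrophic system on $\mathbb R^3_+=\{(z,x):z>0\}$, and put $\overline\nabla^\perp=(0,-\partial_{x_2},\partial_{x_1})$. Without forcing, the weak formulation of [N, Definition 1.1] can be written as

$$\int_{\mathbb R^3_+}\nabla\phi\cdot\big(\nabla\Psi(t)-\nabla\Psi_0\big)=\int_0^t\!\!\int_{\mathbb R^3_+}\big((\overline\nabla^\perp\Psi\cdot\nabla)\nabla\phi\big)\cdot\nabla\Psi,\qquad\phi\in C_c^\infty(\mathbb R^3).\tag{1.5}$$

**Theorem 3 (three dimensions).** *Let $0\le q_0\in L^1(\mathbb R^3_+)$ and $0\le\vartheta_0\in L^1(\mathbb R^2)$ satisfy*

$$\int q_0\log(1+q_0)+\int\vartheta_0\log(1+\vartheta_0)<\infty.$$

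*Let $\Psi_0$ be the solution of $-\Delta\Psi_0=q_0$, $-\partial_z\Psi_0|_{z=0}=\vartheta_0$ given by the Neumann Green function, and assume $\nabla\Psi_0\in L^2(\mathbb R^3_+)$. Then (1.5) has a global solution with $\|\nabla\Psi(t)\|_{L^2}\le\|\nabla\Psi_0\|_{L^2}$.*

Like Delort's theorem, these results require a sign on the singular part of the datum. We do not claim uniqueness or conservation of energy. For $\beta\ge1$ we do not treat general measures; Section 5 exhibits an obstruction to our method at $\beta=1$.

### 1.4. The method and its sources

Our starting point is the reformulation that Novack [N], following [PV], used to reach low integrability. Inverting the divergence turns the transport equation into the momentum equation (1.5). Its nonlinearity is a quadratic stress that the energy bounds in $L^1$, and Novack showed that it is equivalent to the commutator form.

We invert one more derivative. Take test functions that depend only on $s=\omega\cdot x$, for a unit vector $\omega$. The momentum equation becomes $\partial_t\nu=\partial_s^2\sigma$. Here $\nu$ is the projection of the scalar onto the line, and $\sigma(s)$ is the stress integrated over the hyperplane $\omega\cdot x=s$. Thus

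$$\partial_tU=\sigma,\qquad\partial_s^2U=\nu\ge0.$$

The potential $U$ is convex. Its sup-convolution is uniformly close to it. The time derivative of the sup-convolution sees $\sigma$ only at points where a parabola touches $U$ from above. At those points the maximal function of $\nu$ is bounded, and this prevents $\sigma$ from concentrating there. The concentrating part of the stress is therefore the time derivative of a small quantity, up to small errors.

The idea of projecting a concentration set onto a line and adapting the test function to it is due to DiPerna and Majda [DM], for steady Euler flows. Time-dependent versions such as [A] impose geometric conditions on that set. Here the test function is a subgradient of a convex functional of the solution, so its time derivative never appears. Formula (2.2) below is the Irving–Kirkwood stress [IK]. Sup-convolutions and contact sets are standard tools for viscosity solutions [J].

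## 2. The concentration–cancellation theorem

Let $B_\ell(x)$ denote the closed ball. From now on $\ell$ and $r$ range over $\{1,\frac12,\frac14,\dots\}$. For $\mu\in\mathcal M_+(\mathbb R^d)$, put

$$W_r(\mu)=\sum_{\ell\le r}\ell^{-\beta}\int\min\{\mu(B_\ell(x)),\,\ell\}\,d\mu(x).$$

For $\beta>0$, this sum without the truncation at $\ell$ would be comparable to the energy at distances below $r$. With the truncation, $W_r(\mu)\le C\mu(\mathbb R^d)\,r^{1-\beta}$ for every $\mu$ when $\beta<1$.

**Theorem 4.** *Let $d\ge2$ and $\beta\ge0$. Let $K_n$ and $K$ be kernels such that $|K_n(x)|\le A|x|^{-1-\beta}$ and $K_n\to K$ locally uniformly on $\mathbb R^d\setminus\{0\}$. Let $\mu_n:[0,T]\to\mathcal M_+(\mathbb R^d)$ be narrowly continuous, with masses at most $m$, and suppose that $\mu_n(t)\to\mu(t)$ narrowly for every $t$. Assume the following.*

**(H1)** $\displaystyle\sup_n\int_0^TE[K_n,\mu_n]\,dt<\infty$.

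**(H2)** *There are functions $a_n,b_n\ge0$, with $a_n$ bounded in $L^1(0,T)$ and $b_n\to0$ in $L^1(0,T)$, such that for all $t<t'$ and $\varphi\in C_c^\infty(\mathbb R^d)$,*

$$\Big|\int\varphi\,d\big(\mu_n(t')-\mu_n(t)\big)-\int_t^{t'}N[K_n,\mu_n](\varphi)\,d\tau\Big|\le\int_t^{t'}\big(a_n\|\varphi\|_{W^{1,\infty}}+b_n\|\varphi\|_{W^{2,\infty}}\big)\,d\tau.$$

**(H3)** $\displaystyle\lim_{r\to0}\limsup_{n\to\infty}\int_0^TW_r(\mu_n)\,dt=0$. *This is automatic if $\beta<1$.*

*Then for every $\varphi\in C_c^\infty(\mathbb R^d)$,*

$$\int_0^TN[K_n,\mu_n](\varphi)\,dt\longrightarrow\int_0^TN[K,\mu](\varphi)\,dt.$$

### 2.1. Preliminary observations

Fix a smooth radial function $\chi$ with $\mathbf 1_{B_{1/2}}\le\chi\le\mathbf 1_{B_1}$, and put $\chi_R=\chi(\cdot/R)$.

Products of narrowly convergent nonnegative measures converge narrowly. So if $F_n\to F$ uniformly and these functions are bounded and continuous, then

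$$\iint F_n\,d\mu_n(t)\,d\mu_n(t)\to\iint F\,d\mu(t)\,d\mu(t)\quad\text{for each }t,\text{ with a uniform bound.}\tag{2.1}$$

In particular, $E[(\chi_R-\chi_r)K_n,\mu_n]\to E[(\chi_R-\chi_r)K,\mu]$ for $r\le R/2$. Letting $r\to0$ and $R\to\infty$ gives $E[K,\mu]\le\liminf E[K_n,\mu_n]$. By Fatou's lemma, $\int_0^TE[K,\mu]\,dt<\infty$.

Also, (H2) extends to every $\varphi\in W^{2,\infty}(\mathbb R^d)$. Apply it to $\varphi_k=\chi_k\,(\varphi*\rho_{1/k})$. These functions and their gradients converge pointwise, and $\limsup_k\|\varphi_k\|_{W^{j,\infty}}\le\|\varphi\|_{W^{j,\infty}}$ for $j=1,2$. The left side passes to the limit by (H1) and dominated convergence.

### 2.2. The stress across a hyperplane

Fix a unit vector $\omega$. For a kernel $J$ and $\mu\in\mathcal M_+$ with $E[J,\mu]<\infty$, define

$$\sigma[J,\mu](s)=\iint_{\omega\cdot y<s<\omega\cdot x}\omega\cdot J(x-y)\,d\mu(x)\,d\mu(y).\tag{2.2}$$

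By Fubini's theorem, $\|\sigma[J,\mu]\|_{L^1(\mathbb R)}\le E[J,\mu]$. Since $J$ is odd, every $k\in L^\infty(\mathbb R)$ satisfies

$$\int k\,\sigma[J,\mu]\,ds=\frac12\iint_{x\neq y}\omega\cdot J(x-y)\Big(\int_{\omega\cdot y}^{\omega\cdot x}k(s)\,ds\Big)d\mu(x)\,d\mu(y).\tag{2.3}$$

In particular,

$$N[J,\mu](\varphi)=\int f''\,\sigma[J,\mu]\,ds\qquad\text{if }\varphi(x)=f(\omega\cdot x),\ f\in W^{2,\infty}(\mathbb R).\tag{2.4}$$

Theorem 4 reduces to the following statement.

**Claim.** *For every $\omega$ and every $0\le g\in L^1\cap L^\infty(\mathbb R)$,*

$$\int_0^T\!\!\int g\,\sigma[K_n,\mu_n]\,ds\,dt\to\int_0^T\!\!\int g\,\sigma[K,\mu]\,ds\,dt.\tag{2.5}$$

To see the reduction, note first that (2.5) extends by linearity to signed $g$. For real $\varphi\in C_c^\infty$, Fourier inversion in polar coordinates gives

$$\varphi(x)=\int_{\mathbb S^{d-1}}f_\omega(\omega\cdot x)\,d\omega,\qquad f_\omega(s)=\frac1{2(2\pi)^d}\int_{\mathbb R}|\xi|^{d-1}\widehat\varphi(\xi\omega)e^{i\xi s}\,d\xi.$$

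The $f_\omega$ are real and uniformly bounded in $W^{2,\infty}$. The functions $\xi\mapsto|\xi|^{d+1}\widehat\varphi(\xi\omega)$ are uniformly bounded in $W^{2,1}(\mathbb R)$, so $|f_\omega''(s)|\le C(1+s^2)^{-1}$. Apply (2.5) with $g=f_\omega''$ and integrate in $\omega$. Theorem 4 then follows from (2.4), Fubini's theorem and dominated convergence, with the bound supplied by (H1).

### 2.3. A convex corrector

**Lemma 5.** *Let $0\le g\in L^1\cap L^\infty(\mathbb R)$ and $\delta>0$. To every $\nu\in\mathcal M_+(\mathbb R)$ of mass at most $m$ one can assign a number $\mathcal F(\nu)$ and a function $\psi_\nu\in W^{2,\infty}(\mathbb R)$ with the following properties.*

1. *$|\mathcal F(\nu)|+\|\psi_\nu\|_{W^{1,\infty}}\le C\delta$, where $C$ depends only on $m$ and $g$.*
2. *$\mathcal F(\nu')-\mathcal F(\nu)\ge\int\psi_\nu\,d(\nu'-\nu)$ for all such $\nu$ and $\nu'$.*
3. *$\psi_\nu''=w_\nu-g$, where $0\le w_\nu\le\|g\|_\infty\mathbf 1_{S_\nu}$ and*
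$$S_\nu=\{y\in\mathbb R:\ \nu([y-h,y+h])\le4h/\delta\ \text{ for all }h>0\}.$$

*Proof.* The set $S_\nu$ is closed. Let $U(y)=\int_0^y\nu((-\infty,a])\,da$. This function is convex, nondecreasing and $m$-Lipschitz, and

$$U(y)-U(s)=\int\big[(y-a)_+-(s-a)_+\big]\,d\nu(a).\tag{2.6}$$

Define

$$\mathcal F(\nu)=\int g(s)\,\max_{y\in\mathbb R}\Big\{U(y)-U(s)-\frac{(y-s)^2}{2\delta}\Big\}\,ds.$$

The maximum is attained and lies in $[0,m^2\delta/2]$. This gives the bound on $\mathcal F$.

For each $s$ choose a maximizer $y=Y(s)$. Maximality says that

$$U(y+h)\le U(y)+\frac{y-s}\delta\,h+\frac{h^2}{2\delta}\qquad\text{for all }h\in\mathbb R.\tag{2.7}$$

Since $U$ is convex, it follows that $U$ is differentiable at $y$ and that

$$Y(s)=s+\delta\,U'(Y(s))\in[s,s+m\delta].\tag{2.8}$$

For $h>0$, (2.6) and (2.7) give

$$h\,\nu([y-h,y+h])\le\int(2h-|a-y|)_+\,d\nu(a)=U(y+2h)+U(y-2h)-2U(y)\le\frac{4h^2}\delta.$$

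Hence $Y(s)\in S_\nu$.

Let $s<s'$. Test the maximum at $s$ with $Y(s')$ and the maximum at $s'$ with $Y(s)$, and add the two inequalities. This gives $(Y(s')-Y(s))(s'-s)\ge0$. So $Y$ is nondecreasing, and in particular Borel. By (2.8) and convexity,

$$Y(s')-Y(s)\ge s'-s.$$

The preimage under $Y$ of an interval $I$ therefore has measure at most $|I|$. Thus the push-forward of $g\,ds$ under $Y$ has a density $w_\nu$ with $0\le w_\nu\le\|g\|_\infty\mathbf 1_{S_\nu}$.

Now put

$$\psi_\nu(a)=\int g(s)\big[(Y(s)-a)_+-(s-a)_+\big]\,ds.$$

Then $\psi_\nu''=w_\nu-g$ in distributions, which proves (3). By (2.8),

$$0\le\psi_\nu\le m\delta\|g\|_{L^1},\qquad|\psi_\nu'(a)|=\int g(s)\mathbf 1_{\{s\le a<Y(s)\}}\,ds\le m\delta\|g\|_\infty.$$

This completes (1).

Finally, use $Y(s)$ as a competitor in the maximum defining $\mathcal F(\nu')$. By (2.6) for $\nu'$,

$$\mathcal F(\nu')\ge\int\psi_\nu\,d\nu'-\int g(s)\frac{(Y(s)-s)^2}{2\delta}\,ds,$$

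with equality when $\nu'=\nu$. This proves (2). ∎

### 2.4. Proof of the Claim

Fix $\omega$ and $g$, and take $\delta,R\in(0,1]$ and $r\le R/2$. The constants $C$ below do not depend on $n,t,\delta,R,r$.

Fix $n$ for the moment. Let $\nu(t)$ be the push-forward of $\mu_n(t)$ under $x\mapsto\omega\cdot x$. Write

$$\Gamma(t)=\mathcal F(\nu(t)),\qquad\psi_t=\psi_{\nu(t)},\qquad w_t=w_{\nu(t)},$$

$$\sigma=\sigma[K_n,\mu_n],\qquad\sigma^R=\sigma[\chi_RK_n,\mu_n],\qquad\sigma^r=\sigma[\chi_rK_n,\mu_n].$$

The stresses are jointly measurable in $(t,s)$. By (H1) they belong to $L^1(0,T;L^1(\mathbb R))$.

**Step 1: a chain rule.** Let $t,t'\in[0,T]$, in either order. Apply Lemma 5(2), and then (H2) with the time-independent test function $\psi_t(\omega\cdot x)$. By (2.4) and parts (1) and (3) of Lemma 5,

$$\Gamma(t')-\Gamma(t)\ge\int_t^{t'}\!\!\int(w_t-g)\,\sigma(\tau)\,ds\,d\tau-\Big|\int_t^{t'}\eta_n\,d\tau\Big|,\qquad \eta_n=C(\delta a_n+b_n).\tag{2.9}$$

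The same inequality holds with $t$ and $t'$ exchanged. Hence

$$|\Gamma(t')-\Gamma(t)|\le\Big|\int_t^{t'}\big(\|g\|_\infty\|\sigma(\tau)\|_{L^1}+\eta_n\big)\,d\tau\Big|,$$

and $\Gamma$ is absolutely continuous.

Almost every $t$ is a point of differentiability of $\Gamma$, a Lebesgue point of $\eta_n$, and a Lebesgue point of the $L^1(\mathbb R)$-valued function $\sigma$. At such a point, divide (2.9) by $t'-t$, and let first $t'\downarrow t$ and then $t'\uparrow t$. The two resulting inequalities give

$$\Big|\Gamma'(t)-\int(w_t-g)\,\sigma(t)\,ds\Big|\le \eta_n(t).\tag{2.10}$$

No regularity of $t\mapsto w_t$, not even measurability, is needed here or below.

**Step 2: the stress at short distances.** At a fixed such time, write

$$\int g\,\sigma^R=-\int(w_t-g)\sigma+\underbrace{\int(w_t-g)(\sigma-\sigma^R)}_{I_1}+\underbrace{\int w_t(\sigma^R-\sigma^r)}_{I_2}+\underbrace{\int w_t\,\sigma^r}_{I_3}.\tag{2.11}$$

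For $I_1$, use (2.3) with $k=\psi_t''$ and the bounded kernel $(1-\chi_R)K_n$. This gives

$$|I_1|\le CR^{-1-\beta}\|\psi_t'\|_\infty\le C\delta R^{-1-\beta}.$$

For $I_2$, the bound on $w_t$ gives

$$|I_2|\le\|g\|_\infty\,E[(\chi_R-\chi_r)K_n,\mu_n].$$

For $I_3$, use (2.3) and group the pairs $(x,y)$ according to $\ell/2<|x-y|\le\ell$, with $\ell\le r$. On such a pair the integrand is at most $C\ell^{-\beta}$ in absolute value. It vanishes unless some $s\in S_{\nu(t)}$ satisfies $|s-\omega\cdot x|\le\ell$. If there is such an $s$, then

$$\mu_n(B_\ell(x))\le\nu([s-2\ell,s+2\ell])\le8\ell/\delta.$$

Since $\delta\le1$, this implies $\mu_n(B_\ell(x))\le8\delta^{-1}\min\{\mu_n(B_\ell(x)),\ell\}$. Integrate first in $y$, then in $x$, and sum over $\ell$. We obtain

$$|I_3|\le C\delta^{-1}W_r(\mu_n).$$

Together with (2.10) and (2.11), these bounds show that for almost every $t$,

$$\Big|\Gamma'+\int g\,\sigma^R\,ds\Big|\le C\Big(\delta a_n+b_n+\delta R^{-1-\beta}+E[(\chi_R-\chi_r)K_n,\mu_n]+\delta^{-1}W_r(\mu_n)\Big).\tag{2.12}$$

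**Step 3: the limits.** Integrate (2.12) over $(0,T)$, use $|\Gamma|\le C\delta$, and let $n\to\infty$. By (2.1) and $0\le\chi_R-\chi_r\le\chi_R$,

$$\begin{aligned}\limsup_n\Big|\int_0^T\!\!\int g\,\sigma[\chi_RK_n,\mu_n]\,ds\,dt\Big|\le{}&C\delta R^{-1-\beta}+C\int_0^TE[\chi_RK,\mu]\,dt\\&+\frac C\delta\limsup_n\int_0^TW_r(\mu_n)\,dt.\end{aligned}$$

The left side does not depend on $r$ or $\delta$. Let $r\to0$, using (H3), and then let $\delta\to0$. This yields

$$\limsup_n\Big|\int_0^T\!\!\int g\,\sigma[\chi_RK_n,\mu_n]\,ds\,dt\Big|\le C\int_0^TE[\chi_RK,\mu]\,dt.\tag{2.13}$$

The right side involves only the limit $\mu$, and it tends to zero as $R\to0$ by dominated convergence. It also bounds $|\int_0^T\!\int g\,\sigma[\chi_RK,\mu]|$.

It remains to treat distances of order $R$ and larger. The kernels $(1-\chi_R)K_n$ converge uniformly on $\mathbb R^d$, because they converge locally uniformly and decay uniformly at infinity. The function $(x,y)\mapsto\int_{\omega\cdot y}^{\omega\cdot x}g$ is bounded and continuous. So (2.1) and (2.3) give, for each fixed $R$,

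$$\int_0^T\!\!\int g\,\sigma[(1-\chi_R)K_n,\mu_n]\,ds\,dt\to\int_0^T\!\!\int g\,\sigma[(1-\chi_R)K,\mu]\,ds\,dt.$$

Combine this with (2.13) and let $R\to0$. This proves the Claim, and hence Theorem 4. ∎

## 3. Two auxiliary lemmas

We first verify (H3) for $\beta\ge1$. If $\mu=\mu'+\mu''$ with $\mu',\mu''\in\mathcal M_+$, then Fubini's theorem gives

$$\int\min\{\mu(B_\ell(x)),\ell\}\,d\mu(x)\le\int\mu'(B_\ell(y))\,d\mu(y)+\ell\,\mu''(\mathbb R^d).\tag{3.1}$$

**Lemma 6.** *Let $1\le\beta<2$, let $\mu_0$ be as in Theorem 1, and put $\Phi(h)=\int(\mu_0-h)_+\,dx$. Then $W_r(\mu)\to0$ as $r\to0$, uniformly over all functions $\mu\ge0$ on $\mathbb R^2$ such that $\int(\mu-h)_+\le\Phi(h)$ for all $h\ge0$.*

*Proof.* Take $H=1/\ell$, $\mu'=\min(\mu,H)$ and $\mu''=(\mu-H)_+$. By Young's convolution inequality, the right side of (3.1) is at most

$$\pi\ell^2\int(\mu')^2+(\pi+1)\ell^2H\int\mu''\le2\pi\ell^2\int\Big(\tfrac12(\mu')^2+H\mu''\Big).$$

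The last integrand equals $\int_0^H(\mu-h)_+\,dh$. Therefore

$$W_r(\mu)\le2\pi\sum_{\ell\le r}\ell^{2-\beta}\int_0^{1/\ell}\Phi(h)\,dh\le C\int_0^\infty\min(r,1/h)^{2-\beta}\,\Phi(h)\,dh.$$

By dominated convergence, it suffices to show that the last integral is finite for $r=1$. We have $\Phi\le\|\mu_0\|_{L^1}$, and

$$\int_1^\infty h^{\beta-2}\Phi(h)\,dh\le\int_{\{\mu_0>1\}}\mu_0\int_1^{\mu_0}h^{\beta-2}\,dh\,dx.$$

This is at most $\int\mu_0\log(1+\mu_0)$ if $\beta=1$, and at most $(\beta-1)^{-1}\int\mu_0^\beta$ if $\beta>1$. ∎

**Lemma 7.** *Let $\mu_n:[0,\infty)\to\mathcal M_+(\mathbb R^d)$, with $\mu_n(0)$ narrowly convergent. Suppose that for some $\gamma\in(0,2]$ and all $\varphi\in C_c^\infty$,*

$$\Big|\int\varphi\,d\big(\mu_n(t')-\mu_n(t)\big)\Big|\le C|t'-t|\big(\|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_\infty+\|(-\Delta)^{\gamma/2}\varphi\|_\infty\big).$$

*Then a subsequence converges narrowly at every time to a narrowly continuous curve.*

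*Proof.* For $\varphi=\chi_R$, the sum of norms on the right tends to zero as $R\to\infty$. Hence mass is conserved, and the measures $\mu_n(t)$ are tight, uniformly in $n$ and locally uniformly in $t$. Now apply the Arzelà–Ascoli theorem to $t\mapsto\int\varphi\,d\mu_n(t)$, for a countable set of $\varphi\in C_c^\infty$ that is dense in $C_0$. ∎

## 4. Proofs of Theorems 1–3

### Proof of Theorem 2

Lemma 7 gives a convergent subsequence. Along any such subsequence, apply Theorem 4 with $K_n=K^\beta$ and $\mu_n=\theta_n$.

Hypothesis (H1) is assumed. Hypothesis (H2) holds with $a_n=0$ and $b_n=C\varepsilon_n$, because $\|(-\Delta)^{\gamma/2}\varphi\|_\infty\le C\|\varphi\|_{W^{2,\infty}}$. Hypothesis (H3) is automatic for $\beta<1$, and otherwise follows from (1.4) and Lemma 6.

Thus every term of the weak formulation passes to the limit on every interval $[0,T]$. The limit has bounded $E_\beta$ by Section 2.1. ∎

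### Proof of Theorem 1

**Approximation.** Let

$$K_n(x)=x^\perp(|x|^2+n^{-2})^{-1-\beta/2},\qquad G_n(x)=(|x|^2+n^{-2})^{-\beta/2}.$$

Then $|x||K_n(x)|\le G_n(x)\le|x|^{-\beta}$ and $\nabla^\perp G_n=-\beta K_n$. The field $K_n$ is smooth and divergence free, and it is bounded together with its derivatives. Picard iteration therefore solves

$$\partial_tX_n(t,a)=\int K_n\big(X_n(t,a)-X_n(t,b)\big)\,d\theta_0(b),\qquad X_n(0,a)=a,$$

for all time, and each $X_n(t,\cdot)$ is an area-preserving diffeomorphism.

Let $\mu_n(t)$ and $\zeta_n(t)$ be the push-forwards of $\mu_0$ and $\zeta_0$, and put $\theta_n=\mu_n-\zeta_n$. The distribution function of $\zeta_n$ is constant in time. So is that of $\mu_n$ when $\mu_0$ is a function. With $v_n=K_n*\zeta_n$, we have

$$\frac d{dt}\int\varphi\,d\theta_n=N[K_n,\theta_n](\varphi),\qquad\frac d{dt}\int\varphi\,d\mu_n=N[K_n,\mu_n](\varphi)-\int v_n\cdot\nabla\varphi\,d\mu_n.\tag{4.1}$$

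**The energy.** The fields $\nabla G_n*\theta_n$ and $K_n*\theta_n$ are orthogonal, so

$$\frac d{dt}\iint G_n(x-y)\,d\theta_n\,d\theta_n=2\int(\nabla G_n*\theta_n)\cdot(K_n*\theta_n)\,d\theta_n=0.\tag{4.2}$$

Expand $\theta_n=\mu_n-\zeta_n$ in this conserved quantity. The terms containing $\zeta_n$ are uniformly bounded, because

$$\|G_n*\zeta_n\|_\infty\le C(\|\zeta_0\|_{L^1}+\|\zeta_0\|_\infty).$$

The diagonal contributes $n^\beta\sum_a\mu_0(\{a\})^2$, which is constant in time. Hence

$$\iint_{x\ne y}G_n(x-y)\,d\mu_n(t)\,d\mu_n(t)\le E_\beta(\mu_0)+C.$$

It follows that

$$\sup_{n,t}E[K_n,\mu_n+\zeta_n]<\infty.\tag{4.3}$$

**The drift.** We claim that

$$\sup_{n,t}\int|v_n|\,d\mu_n<\infty.\tag{4.4}$$

For $\beta>1$ we have $v_n=0$. For $\beta<1$ the $v_n$ are uniformly bounded, since $|x|^{-1-\beta}\in L^1+L^\infty$.

For $\beta=1$ we have $\widehat{G_n}(\xi)=2\pi|\xi|^{-1}e^{-|\xi|/n}$. So, up to a constant, the components of $v_n$ are Riesz transforms of a Poisson average of $\zeta_n$. The Riesz transforms have norm at most $Cp$ on $L^p$ for $p\ge2$ [St, Chapter II]. Thus $\|v_n\|_{L^p}\le Bp$ for $p\ge2$, with $B>0$ independent of $n,t,p$. For $c=1/(2eB)$ we get

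$$\int\big(e^{c|v_n|}-1-c|v_n|\big)\,dx\le\sum_{p\ge2}\frac{(cBp)^p}{p!}\le1.$$

Young's inequality $ab\le a\log(1+a)+e^b-1-b$, valid for $a,b\ge0$, now gives

$$c\int|v_n|\,\mu_n\,dx\le\int\mu_0\log(1+\mu_0)\,dx+1.$$

This proves (4.4).

**Passage to the limit.** By (4.1), (4.3) and (4.4), Lemma 7 applies to $\mu_n$ and to $\zeta_n=\mu_n-\theta_n$. Along a subsequence, $\mu_n(t)\to\mu(t)$ and $\zeta_n(t)\to\zeta(t)$ narrowly for every $t$. The bounds on the masses, on $E_\beta(\mu)$, on $\|\zeta\|_\infty$, and on the entropy or $L^\beta$ norm of $\mu$ follow by lower semicontinuity.

The sequence $\mu_n$ satisfies (H1) by (4.3). It satisfies (H2), with $a_n=C$ and $b_n=0$, by (4.1) and (4.4). It satisfies (H3) automatically or by Lemma 6. So Theorem 4 gives the convergence of $\int_0^TN[K_n,\mu_n](\varphi)\,dt$.

Every other term of $N[K_n,\theta_n](\varphi)$ contains a factor $\zeta_n$. In these terms, write $K_n=\chi_RK_n+(1-\chi_R)K_n$. The first part contributes $O(R^{2-\beta})$, uniformly in $n$ and also in the limit, since $\zeta_n$ and $\zeta$ are bounded. The second part converges by narrow convergence, as in (2.1). Hence $\theta=\mu-\zeta$ satisfies (1.2).

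**The energy inequality.** Suppose that $\beta>0$ and $\mu_0$ has no atoms. At time zero, the quantity conserved in (4.2) converges to $c_\beta\|\theta_0\|^2_{\dot H^{-\alpha}}$. At time $t$, the terms containing $\zeta_n$ converge by the splitting just used. For the remaining term, $G_n\ge G_k$ when $n\ge k$. Letting $n\to\infty$ and then $k\to\infty$ gives

$$\liminf_n\iint G_n(x-y)\,d\mu_n(t)\,d\mu_n(t)\ge\iint|x-y|^{-\beta}\,d\mu(t)\,d\mu(t),$$

with the diagonal included. So $\mu(t)$ has no atoms, and $\|\theta(t)\|_{\dot H^{-\alpha}}\le\|\theta_0\|_{\dot H^{-\alpha}}$. ∎

### Proof of Theorem 3

Write $X=(z,x)\in\mathbb R^3$, $G=(4\pi|X|)^{-1}$ and $K=\overline\nabla^\perp G$. We use Theorem 4 with $d=3$ and $\beta=1$. Put

$$\mu_0=q_0(|z|,x)\,dz\,dx+2\vartheta_0(x)\,\delta_0(dz)\,dx.$$

The even extension of $\Psi_0$ is $G*\mu_0$, and

$$\iint G(X-X')\,d\mu_0\,d\mu_0=2\|\nabla\Psi_0\|_{L^2(\mathbb R^3_+)}^2<\infty.$$

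Construct $\mu_n$ as in the preceding proof, now with $G_n=(4\pi)^{-1}(|X|^2+n^{-2})^{-1/2}$ and $K_n=\overline\nabla^\perp G_n$. The flow commutes with $z\mapsto-z$. It preserves each horizontal plane and the area on it. So $\mu_n(t)$ has the same form as $\mu_0$, with densities $q_n$ and $\vartheta_n$ that are equimeasurable with $q_0$ and $\vartheta_0$. Identity (4.2) gives (H1), and (H2) holds with $a_n=b_n=0$.

To check (H3), apply (3.1) with $\mu'$ obtained by truncating both densities at height $\ell^{-1/2}$. Then $\mu'(B_\ell)\le C\ell^{3/2}$, so

$$W_r(\mu_n)\le C\sum_{\ell\le r}\Big(\ell^{1/2}+\int(q_0-\ell^{-1/2})_++\int(\vartheta_0-\ell^{-1/2})_+\Big).$$

This is the tail of a convergent series, because $\sum_{j\ge0}(a-2^{j/2})_+\le Ca\log(1+a)$ for $a\ge0$.

Lemma 7 and Theorem 4 now give an even limit $\mu(t)$ that satisfies (1.2) on $\mathbb R^3$ with kernel $K$. Its energy is at most the initial energy, as in the preceding proof. Put $\Psi=G*\mu$. For $\varphi\in C_c^\infty(\mathbb R^3)$ we have

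$$\int\varphi\,d\mu=\int\nabla\varphi\cdot\nabla\Psi,\qquad N[K,\mu](\varphi)=\int\big((\overline\nabla^\perp\Psi\cdot\nabla)\nabla\varphi\big)\cdot\nabla\Psi.$$

To prove the second identity, first replace $\mu$ by $\mu*\rho_\varepsilon$ and integrate by parts in $\int(-\Delta\Psi)\,\overline\nabla^\perp\Psi\cdot\nabla\varphi$. The extra term $\frac12\int\overline\nabla^\perp|\nabla\Psi|^2\cdot\nabla\varphi$ vanishes. Then let $\varepsilon\to0$, using (1.3) and $\nabla\Psi\in L^2$.

Thus (1.5) holds with $\mathbb R^3$ in place of $\mathbb R^3_+$. Given $\phi\in C_c^\infty(\mathbb R^3)$, let $\varphi(z,x)=\phi(|z|,x)$. Both $\varphi$ and its horizontal gradient are Lipschitz, and $\partial_z^2\varphi$ does not occur in the identity. So $\varphi$ is admissible by mollification. The integrands are then even in $z$, and dividing by two gives (1.5). ∎

## 5. Hypothesis (H3) cannot be dropped at $\beta=1$

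For $\beta<1$, Theorem 4 needs no hypothesis on the size of $\mu_n$ beyond mass and energy. This range is sharp.

**Proposition 8.** *For $K_n=K^1$ there is a time-independent sequence $\mu_n\ge0$ that satisfies (H1) and (H2) and tends to zero in $L^1(\mathbb R^2)$, but has $N[K^1,\mu_n](\varphi)\not\to0$ for some $\varphi\in C_c^\infty$.*

*Proof.* Take $0\le p\in C_c^\infty(0,1)$ with $p\not\equiv0$. For $\varepsilon\to0$, put $\lambda=\log(1/\varepsilon)$ and

$$\mu_\varepsilon(x)=\lambda^{-1/2}\varepsilon^{-1}p(x_1)\mathbf 1_{[0,\varepsilon]}(x_2).$$

The mass tends to zero. For $x$ in the rectangle $Q=[0,1]\times[0,\varepsilon]$,

$$\int_Q\frac{dy}{|x-y|}\le C\varepsilon\lambda,\qquad\int_Q\frac{\min(|x-y|,\varepsilon)}{|x-y|^2}\,dy\le C\varepsilon.\tag{5.1}$$

The first estimate gives (H1).

Write $\nabla\varphi(x)=v(x_1)+\tilde v(x)$, where $v(s)=\nabla\varphi(s,0)$. On $Q$,

$$|\tilde v(x)-\tilde v(y)|\le2\|\nabla^2\varphi\|_\infty\min(|x-y|,\varepsilon).$$

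By (5.1), the contribution of $\tilde v$ to $N$ is at most $C\lambda^{-1}\|\nabla^2\varphi\|_\infty$. The contribution of $v_1$ vanishes, as one sees by exchanging $x_2$ and $y_2$. After a change of variables, the contribution of $v_2$ is

$$\frac12\int_{-1}^1\kappa_\varepsilon(h)\int v_2(s)\,p(s)\,\frac{p(s-h)-p(s+h)}h\,ds\,dh,$$

where

$$\kappa_\varepsilon(h)=\frac1{\lambda\varepsilon^2}\int_0^\varepsilon\!\!\int_0^\varepsilon\frac{h^2\,da\,db}{(h^2+(a-b)^2)^{3/2}}.$$

We have

$$h^2(h^2+\varepsilon^2)^{-3/2}\le\lambda\kappa_\varepsilon(h)\le\min(1/|h|,\,2/\varepsilon).$$

So $\kappa_\varepsilon\,dh\to2\delta_0$ narrowly on $[-1,1]$. It follows that

$$|N[K^1,\mu_\varepsilon](\varphi)|\le C\|\nabla\varphi\|_\infty+C\lambda^{-1}\|\nabla^2\varphi\|_\infty,$$

which is (H2). It also follows that

$$N[K^1,\mu_\varepsilon](\varphi)\to-\int v_2\,(p^2)'\,ds=\int p(s)^2\,\partial_1\partial_2\varphi(s,0)\,ds.$$

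This is nonzero for suitable $\varphi$. ∎

The sequence in Proposition 8 is bounded in $L(\log L)^{1/2}$. It does not consist of exact solutions, so it limits Theorem 4 but does not disprove existence. Whether SQG has a global weak solution for every nonnegative measure of finite energy remains open.
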